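\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The zeros of Legendre polynomials]{The arithmetic of the zeros \\ of Legendre polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture, made by Stieltjes in 1890, that every Legendre polynomial is irreducible over $\Q$ once the zero at the origin is removed in odd degree. It follows that two Legendre polynomials have no common zero other than the origin. We also determine the Galois group in every degree, as conjectured by Cullinan and Hajir. The proof applies the product formula to a weight of Gaussian quadrature. Finally, we extend the irreducibility statement to Jacobi polynomials of large degree with fixed nonnegative integer parameters.
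\end{abstract}

\maketitle

\section{Introduction}

The {\bf Legendre polynomials} $P_n\in\Q[T]$ are defined by $P_0=1$, $P_1=T$, and the linear recurrence
\begin{equation}\label{recurrence}
(n+1)P_{n+1}=(2n+1)\,T\,P_n-n\,P_{n-1}.
\end{equation}
The $n$ zeros of $P_n$ are simple, lie in $(-1,1)$, and are symmetric about $0$. Throughout, $n\geq 2$, and we write $n=2m+\delta$ with $\delta\in\{0,1\}$. The {\bf reduced Legendre polynomial} is the even polynomial
$$P_n^*:=P_n/T^{\delta}$$
of degree $2m$. Its zeros are the nonzero zeros of $P_n$. In a letter to Hermite in 1890, Stieltjes proposed the following.

\begin{conjecture}\cite{HS}\label{Stieltjes}
The polynomial $P_n^*$ is irreducible over $\Q$.
\end{conjecture}

Holt \cite{Holt}, Ille \cite{Ille}, and Wahab \cite{Wahab} proved this for degrees $n$ of special shapes, for example when $n$ is very close to a prime. Their arguments rest on congruences and Newton polygons. Applied to an arbitrary $n$, such arguments produce one irreducible factor of nearly full degree, and the difficulty is to exclude a second factor of small degree. Our main result does this.

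\begin{theorem}\label{main}
Conjecture \ref{Stieltjes} holds for every $n\geq 2$.
\end{theorem}

Stieltjes also expected that the origin is the only common zero of two Legendre polynomials. This is a problem of unlikely intersections: it asks for the parameters $T=t$ at which the sequence \eqref{recurrence} vanishes twice. It reappears in the study of nodal lines of spherical harmonics \cite{BR}. The most recent work on it known to us is by Mangoubi and Weller Kadets \cite{MWK}, who show that for fixed $t\neq0$ the number of $n\leq N$ with $P_n(t)=0$ is subpolynomial in $N$.

\begin{cor}\label{common}
A nonzero complex number is a zero of at most one Legendre polynomial.
\end{cor}

The Galois group $G_n$ of $P_n$ over $\Q$ permutes the $m$ pairs $\{t,-t\}$ of nonzero zeros. It is therefore a subgroup of the {\bf hyperoctahedral group} $(\Z/2\Z)^m\rtimes S_m$. Cullinan and Hajir conjectured that it is the whole group, and gave evidence for this under the assumption of Conjecture \ref{Stieltjes} \cite{CH}.

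\begin{theorem}\label{Galois}
For every $n\geq 2$ we have $G_n=(\Z/2\Z)^m\rtimes S_m$.
\end{theorem}

\noindent
For example, the nodes of the $n$-point Gauss--Legendre quadrature rule can be expressed by radicals if and only if $n\leq 9$.

The method also applies to the Jacobi polynomials $P_n^{(\alpha,\beta)}$ with integer parameters. Up to constant factors, these include the derivatives of the Legendre polynomials, and their zeros give the free nodes of the quadrature rules of Radau and Lobatto.

\begin{theorem}\label{Jacobi}
Fix integers $\alpha,\beta\geq 0$. For all sufficiently large $n$, the nonzero zeros of $P_n^{(\alpha,\beta)}$ form a single Galois orbit over $\Q$.
\end{theorem}

Here is the idea behind Theorem \ref{main}. Suppose that $t\neq0$ is a zero of $P_n$ of small degree, and let $\lambda\in\Q(t)$ be its quadrature weight. All conjugates of $x=(t-1)/2$ lie in $(-1,0)$, and this forces $x$ to have a denominator. At the places dividing that denominator, $\lambda$ is essentially the square of the remainder in a Pad\'e approximation to the logarithm, so it is very small. These places contribute a factor of at most about $5^{-n}$ to the product formula. The trivial bound for the denominator of $\lambda$ is about $e^{2n}$, which gives no contradiction. But the primes between $n/2$ and $n$ cannot occur in that denominator when $t$ has small degree. This lowers the bound to about $e^n$, and $e<5$.

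\begin{remark}
Several ingredients are classical. The Newton polygons of Section \ref{reduction} go back to \cite{Holt, Wahab}, the congruence in Lemma \ref{middle} is a case of one due to Schur (see \cite{Wahab}), and the use of tame inertia to study $G_n$ is taken from \cite{CH}. The Pad\'e approximations and the estimates for their denominators are those of the irrationality proofs of Alladi--Robinson and Beukers \cite{AR, Beukers}. Lemma \ref{height} is a variant of Schinzel's height bound for totally real numbers \cite{Schinzel}. What we add is the evaluation of these approximations, at all places at once, at a zero of $P_n$ itself.
\end{remark}

\bigskip\noindent
{\bf Contents of this article.} Section \ref{reduction} describes the zeros of $P_n$ at the primes between $n/2$ and $2n$, and reduces Conjecture \ref{Stieltjes} to a statement about zeros of degree at most $n/5$. In Section \ref{consequences} we deduce Corollary \ref{common} and Theorem \ref{Galois} from Theorem \ref{main}. Theorem \ref{main} is proved in Section \ref{weights}, which does not depend on Section \ref{consequences}, and Theorem \ref{Jacobi} is proved in Section \ref{Jacobi section}. All numerical checks can be done by hand.

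\bigskip
\section{Reduction modulo large primes}\label{reduction}

This section collects the local facts that we need. In \S\ref{special} we use them to settle Conjecture \ref{Stieltjes} for $n\leq 12$ and to bound the degree of a second factor in general.

\subsection{An integral model}
Put $T=1+2X$ and $Y=X(1+X)$, so that $1-T^2=-4Y$. The {\bf shifted Legendre polynomial} is
\begin{equation}\label{explicit}
L_n(X):=P_n(1+2X)=\sum_{k=0}^n\frac{(n+k)!}{k!^2\,(n-k)!}\,X^k\ \in\ \Z[X].
\end{equation}
We will use the following standard identities \cite[Chapter IV]{Szego}, in which $[Z^n]$ denotes the coefficient of $Z^n$:
\begin{gather}
L_n=[Z^n]\,(1+TZ+YZ^2)^n, \label{coefficient}\\
YL_n''+TL_n'=n(n+1)L_n, \label{ODE}\\
L_n(0)=1,\qquad L_n(-1)=(-1)^n,\qquad P_n^*(0)=\pm\frac{n!}{4^m\,m!^2}. \label{values}
\end{gather}

\begin{lemma}\label{separable}
Let $F\in\F_p[X]$ have degree less than $p$ and satisfy $F(0)F(-1)\neq0$. If $YF''+AF'+BF=0$ for some $A,B\in\F_p[X]$, then $F$ has no multiple zero in $\overline{\F}_p$.
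\end{lemma}

\begin{proof}
At a zero of multiplicity $\mu\geq2$ we have $Y\neq0$ and $\mu<p$. So $YF''$ vanishes there to order exactly $\mu-2$, while $AF'+BF$ vanishes to order at least $\mu-1$.
\end{proof}

\subsection{Primes between $n$ and $2n$}
For a prime $p$ with $n<p<2n$, set
$$\ell(p):=\frac{2n+1-p}{2}.$$
This is an integer with $1\leq \ell(p)\leq m$.

\begin{lemma}\label{large}
Let $n<p<2n$ be prime. Then $P_n^*$ has an irreducible factor of degree $2\ell(p)$ over $\Q_p$. Some element of $G_n$ permutes the zeros of this factor in a single cycle and fixes all other zeros of $P_n$.
\end{lemma}

\begin{proof}
Let $r=p-n-1$. The coefficient of $X^k$ in \eqref{explicit} has $p$-adic valuation $0$ for $k\leq r$ and valuation $1$ for $k>r$. The Newton polygon therefore consists of a horizontal segment of length $r$ and a segment of length $n-r=2\ell(p)$ and height $1$. The second segment gives a factor over $\Q_p$ of degree $2\ell(p)\geq2$ which remains irreducible over the maximal unramified extension $\Q_p^{\rm nr}$. Since $2\ell(p)<p$, a zero of this factor generates a tame, hence cyclic, extension of $\Q_p^{\rm nr}$.

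The other $r$ zeros of $L_n$ are integral. Their reductions are distinct, by Lemma \ref{separable} with \eqref{ODE} and \eqref{values}, so they lie in $\Q_p^{\rm nr}$. A generator of the Galois group of the cyclic extension gives the required element.
\end{proof}

\subsection{Primes between $n/2$ and $n$}

\begin{lemma}\label{middle}
Let $p$ be an odd prime with $n/2<p\leq n$, and let $t=1+2x\in\overline{\Q}_p$ be a zero of $P_n^*$ with $|x|_p\leq1$.
\begin{enumerate}
\item If $|t|_p=1$, then $|L_n'(x)|_p=1$.
\item The zeros of $P_n^*$ of absolute value less than $1$ are the zeros of a single irreducible factor over $\Q_p$, of even degree at least $p-\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=p+r$ with $0\leq r<p$. Modulo $p$ we have
$$(1+TZ+YZ^2)^n\equiv(1+T^pZ^p+Y^pZ^{2p})\,(1+TZ+YZ^2)^r.$$
Since $2r<n<2p$, formula \eqref{coefficient} gives
\begin{equation}\label{Schur}
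L_n\equiv T^pL_r \pmod p.
\end{equation}
By Lemma \ref{separable}, the reduction of $L_r$ has no multiple zero. If $|t|_p=1$, then $x$ reduces to a simple zero of $L_n$, and this proves (1).

For (2), note that $P_n^*\in\Z_p[T]$. By \eqref{Schur}, its reduction is nonzero and vanishes at $T=0$ to some order $\mu\geq p-\delta$. This order is even because $P_n^*$ is even. By \eqref{values}, the constant term of $P_n^*$ has valuation exactly $1$. So the zeros in question correspond to a segment of the Newton polygon of length $\mu$ and height $1$.
\end{proof}

\subsection{Some special cases of Conjecture \ref{Stieltjes}}\label{special}
We will use the theorem of Nagura \cite{Nagura}: for every integer $N\geq25$ there is a prime $p$ with $N<p<6N/5$.

\begin{prop}\label{small factor}
Suppose that $P_n^*$ is reducible over $\Q$, and let $p$ be the least prime greater than $n$. Then $n\geq13$, and $P_n^*$ has a zero whose degree $D$ over $\Q$ satisfies
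\begin{equation}\label{degree}
D\ \leq\ 2\left\lfloor\frac{p-n-1}{2}\right\rfloor\ \leq\ \frac n5.
\end{equation}
\end{prop}

\begin{proof}
We have $p<2n$ by Bertrand's postulate. By Lemma \ref{large}, $P_n^*$ has an irreducible factor over $\Q$ of degree at least $2n+1-p$. The complementary factor has degree at most
$$2m-(2n+1-p)=p-n-1-\delta,$$
which is the middle term of \eqref{degree}. For $n\leq12$ this number is $0$ unless $n=7$ or $8$. In these two cases $P_n^*$ is irreducible over $\Q_7$, by Lemma \ref{middle}(2). So $n\geq 13$.

The middle term of \eqref{degree} is at most $2$ for $13\leq n\leq22$, and it equals $4$ for $n=23,24$. For $n\geq25$ it is less than $n/5$ by Nagura's theorem.
\end{proof}

\bigskip
\section{Consequences of Theorem \ref{main}: common zeros and Galois groups}\label{consequences}

Here we take Theorem \ref{main} for granted and derive Corollary \ref{common} and Theorem \ref{Galois}.

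\subsection{Common zeros}

\begin{proof}[Proof of Corollary \ref{common}]
Suppose that $P_n$ and $P_{n'}$ share a nonzero zero, with $n<n'$. Then $n\geq2$, and the irreducible polynomials $P_n^*$ and $P_{n'}^*$ are proportional. Comparing degrees gives $n'=n+1$. By \eqref{recurrence}, a common zero of $P_n$ and $P_{n+1}$ would be a zero of $P_0=1$.
\end{proof}

\subsection{Cycle lengths}
Let $\overline G_n$ be the image of $G_n$ in $S_m$, and let
$$\cL_n:=\{\ell(p)\ :\ p\text{ prime},\ n<p<2n\}.$$
For $\ell\in\cL_n$, Lemma \ref{large} gives a $2\ell$-cycle $\sigma\in G_n$. It commutes with $t\mapsto-t$, so $\sigma^\ell$ acts as $t\mapsto-t$ on the support of $\sigma$. Thus
\begin{itemize}
\item $\overline G_n$ contains an $\ell$-cycle; and
\item $G_n\cap(\Z/2\Z)^m$ contains a vector of {\bf weight} $\ell$, that is, a vector with exactly $\ell$ nonzero coordinates.
\end{itemize}

We need two facts about primes. First, Molsen proved that for $N\geq118$ there is a prime between $N$ and $4N/3$ in each invertible residue class modulo $12$ \cite{Molsen}. Second, Rosser and Schoenfeld \cite[Theorems 9, 13, and 4]{RS} proved that Chebyshev's functions $\theta$ and $\psi$ satisfy
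\begin{equation}\label{upper}
\theta(z)<1.01624\,z,\qquad \psi(z)-\theta(z)<1.4262\sqrt z\qquad(z>0),
\end{equation}
\begin{equation}\label{lower}
\theta(z)>z\left(1-\frac1{2\log z}\right)\qquad(z\geq563).
\end{equation}

\begin{lemma}\label{lengths}
Let $n\geq7$. Then $\cL_n$ contains an even number and an odd number. Moreover, for each divisor $b$ of $m$ with $1<b<m$, some $\ell\in\cL_n$ satisfies $\ell\geq b$ and $b\nmid\ell$.
\end{lemma}

\begin{proof}
A prime $p$ with $n<p\leq 3n/2+1$ has $\ell(p)\geq m/2\geq b$. If this range contains twin primes $p$ and $p+2$, then the two lengths are consecutive and both assertions follow. The twin primes with
$$p=11,\ 17,\ 29,\ 41,\ 59,\ 71,\ 101,\ 149,\ 197,\ 281,\ 419$$
cover all $n$ with $7\leq n\leq418$ except $n=7,11,17,18,19$. For these five values, the assertions can be read from
\begin{gather*}
\cL_7=\{1,2\},\qquad \cL_{11}=\{2,3,5\},\qquad \cL_{17}=\{2,3,6,8\},\\
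\cL_{18}=\{3,4,7,9\},\qquad \cL_{19}=\{1,4,5,8\}.
\end{gather*}

Now let $n\geq419$ and $I=(n,3n/2]$. By Molsen's theorem, $I$ contains primes $p\equiv1$ and $p'\equiv11$ modulo $12$. Then $\ell(p)-\ell(p')\equiv5\pmod 6$, which proves the first assertion.

Suppose that $b$ divides $\ell(p)$ for every prime $p\in I$. By the last congruence, $b$ is prime to $6$, so it has a prime factor $q\geq5$. All primes in $I$ then lie in one residue class modulo $2q$. This class has $k$ or $k+1$ members in $I$, where $k=\lfloor n/4q\rfloor$. The product of $k$ consecutive members is divisible by the part of $k!$ prime to $2q$. That part has no prime factor in $I$, and it is at least
$$\frac{k!}{2^k\,q^{k/(q-1)}}\geq\frac{k!}{3^k}.$$
It follows that
$$\prod_{p\in I}p\ \leq\ \frac{3n}2\cdot\frac{(9n/2)^k}{k!}\ \leq\ \frac{3n}{2}\,(18eq)^{n/4q}\ \leq\ \frac{3n}2\,e^{0.28n}.$$
For the second inequality we used $k!\geq(k/e)^k$ and the fact that $(9en/2k)^k$ increases with $k$ for $k\leq n/4q$. On the other hand, \eqref{upper} and \eqref{lower} give $\theta(3n/2)-\theta(n)>0.36\,n$. Since $0.08\,n>\log(3n/2)$, this is a contradiction.
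\end{proof}

\subsection{The Galois group}

\begin{proof}[Proof of Theorem \ref{Galois}]
By Theorem \ref{main}, the group $\overline G_n$ is transitive. Assume first that $n\geq7$.

Suppose that $\overline G_n$ preserves a partition into blocks of size $b$, with $1<b<m$. If a block contains both a fixed point of a cycle and a point of its support, then it contains the whole support. Hence the support of a cycle of length $\ell\geq b$ is a union of blocks, and $b\mid\ell$. This contradicts Lemma \ref{lengths}. So $\overline G_n$ is primitive.

By theorems of Jordan and Marggraf \cite[\S13]{Wielandt}, a primitive subgroup of $S_m$ contains $A_m$ if it contains a transposition, a $3$-cycle, or an $\ell$-cycle with $1<\ell<m/2$. For $n\geq16$, apply Nagura's theorem to $N=2n+1-m$. Here $N\geq25$ and $6N/5\leq 2n-1$, so we obtain a prime $p$ with $1<\ell(p)<m/2$. For $7\leq n\leq14$, one of $2n-3$ and $2n-5$ is a prime greater than $n$, so $\cL_n$ contains $2$ or $3$. For $n=15$ we have $\ell(23)=4$, and the only transitive subgroup of $S_7$ containing a $4$-cycle is $S_7$. In every case $\overline G_n\supset A_m$. As $\cL_n$ contains an even number, $\overline G_n=S_m$.

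The kernel $V=G_n\cap(\Z/2\Z)^m$ is therefore stable under all permutations of the coordinates. By Lemma \ref{lengths}, it contains nonzero vectors of both even and odd weight. One of them has weight less than $m$. Adding to it its image under a suitable transposition, we get a vector of weight $2$. So $V$ contains all vectors of even weight, as well as one of odd weight, and $V=(\Z/2\Z)^m$.

It remains to treat $n\leq6$. For $n=2,3$ the statement is the irreducibility of a quadratic. For $n=4$ we have $\cL_4=\{1,2\}$, and the argument for $V$ applies. For $n=5$ we have $8P_5^*=63T^4-70T^2+15$. An irreducible quartic $aT^4+bT^2+c$ has Galois group of order $8$ unless $ac$ or $ac(b^2-4ac)$ is a square. Here both numbers have $3$-adic valuation $3$. For $n=6$ we have
$$L_6=1+42Y+378Y^2+924Y^3.$$
The discriminant of this cubic is $2^5\,3^4\,5^2\,7^2$, which is not a square, so $\overline G_6=S_3$. Finally, $\ell(11)=1$ gives $V=(\Z/2\Z)^3$.
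\end{proof}

\bigskip
\section{Quadrature weights: the proof of Theorem \ref{main}}\label{weights}

For a prime $p$, define
$$\kappa_p:=\begin{cases}\lfloor\log_pn\rfloor&\text{if }p\leq n/2,\\ 0&\text{if }p>n/2,\end{cases}
\qquad\text{and let}\qquad \Lambda_n:=\prod_pp^{\kappa_p}.$$
We also set $\eps_2=2$ and $\eps_p=1$ for odd $p$. We will prove the following inequality and then show that it is incompatible with Proposition \ref{small factor}.

\begin{prop}\label{key}
Let $n\geq13$. If $P_n^*$ has a zero of degree $D\leq n/5$ over $\Q$, then
$$5^{\,n-D}\leq2\Lambda_n^2.$$
\end{prop}

Fix such a zero $t$, and put
$$x=\frac{t-1}2,\qquad y=x(1+x),\qquad K=\Q(t).$$
For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$, and let $n_v=[K_v:\Q_v]/D$. The $n_v$ sum to $1$ over the places above a given place of $\Q$. The product formula reads $\prod_v|z|_v^{n_v}=1$ for $z\in K^\times$. Ramification indices in $K$ are at most $D$, so for $v\mid p$ and $z\in K$ we have
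\begin{equation}\label{discrete}
|z|_v>1\quad\Longrightarrow\quad|z|_v^D\geq p.
\end{equation}

\subsection{The denominator of a zero}

\begin{lemma}\label{height}
At every finite place $v$ we have $|x|_v\geq1$ and $|y|_v=|x|_v^2$. Moreover,
$$\prod_{v\nmid\infty}|y|_v^{n_v}\geq5.$$
\end{lemma}

\begin{proof}
By \eqref{values}, the numbers $1/x$ and $1/(1+x)$ are algebraic integers, and the first assertion follows. Hence
$$u:=-\frac1y-4=\frac{4t^2}{1-t^2}$$
is an algebraic integer. Its images $u_1,\dots,u_D$ under the embeddings of $K$ are positive, because the conjugates of $t$ are nonzero and lie in $(-1,1)$. So their product is at least $1$. The product formula and H\"older's inequality give
$$\prod_{v\nmid\infty}|y|_v^{n_v}=\prod_{i=1}^D(4+u_i)^{1/D}\geq4+\prod_{i=1}^Du_i^{1/D}\geq5.$$
\end{proof}

\subsection{The weight and the Pad\'e remainder}
The {\bf polynomial of the second kind} is
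$$W_n(X):=\int_{-1}^0\frac{L_n(X)-L_n(s)}{X-s}\,ds.$$
The integrand lies in $\Z[X,s]$ and has degree $n-1$ in $s$. Writing $d_N=\operatorname{lcm}(1,\dots,N)$, we therefore have
\begin{equation}\label{denominator}
d_nW_n\in\Z[X].
\end{equation}
The {\bf Gauss weight} of the node $x$, for Lebesgue measure on $[-1,0]$, is
$$\lambda:=\int_{-1}^0\frac{L_n(s)}{L_n'(x)(s-x)}\,ds=\frac{W_n(x)}{L_n'(x)}.$$
Christoffel's formula \cite[(15.3.1)]{Szego}, rescaled to an interval of length $1$, says that $1/\lambda=(1-t^2)P_n'(t)^2=-yL_n'(x)^2$. Hence
\begin{equation}\label{weight}
\lambda=-\frac{1}{yL_n'(x)^2}=-y\,W_n(x)^2.
\end{equation}
The $n$ Gauss weights are positive and sum to $1$, and the weights at $t$ and $-t$ are equal. Each conjugate of $\lambda$ is the weight at a nonzero zero of $P_n$. Thus $\lambda\neq0$ and
\begin{equation}\label{archimedean}
|\lambda|_v\leq\tfrac12\qquad\text{for all }v\mid\infty.
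\end{equation}

Expanding $1/(X-s)$ in powers of $1/X$ in the definition of $W_n$, we get an identity of formal Laurent series:
\begin{equation}\label{Pade}
L_n(X)\sum_{j\geq0}\frac{(-1)^j}{j+1}X^{-j-1}-W_n(X)=\sum_{i\geq0}c_i\,X^{-n-1-i},
\end{equation}
where
$$c_i=\int_{-1}^0s^{n+i}L_n(s)\,ds.$$
The terms $X^{-1},\dots,X^{-n}$ are absent on the right because $L_n$ is orthogonal to all polynomials of lower degree. Note that $d_{2n+1+i}\,c_i\in\Z$.

\subsection{Estimates at the finite places}

\begin{lemma}\label{remainder}
If $v\mid p$ and $|x|_v>1$, then
$$|W_n(x)|_v\leq\eps_p\,p^{\kappa_p}\,|x|_v^{D-n-1}.$$
\end{lemma}

\begin{proof}
The absolute values $|\cdot|_v$ of the coefficients of the two series in \eqref{Pade} grow at most linearly. So both series converge in $K_v$ at $X=x$, and the identity may be evaluated there. As $L_n(x)=0$, we obtain
\begin{equation}\label{max}
|W_n(x)|_v\leq|x|_v^{-n-1}\,\max_{i\geq0}\,|c_i|_v\,|x|_v^{-i}.
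\end{equation}

Let $Q=\eps_p\,p^{\kappa_p+1}$, which is a power of $p$. We have $pQ\geq3n$. Indeed, if $p\leq n/2$, then $p^{\kappa_p+1}>n$ and $\eps_pp\geq3$; and if $p>n/2$, then $pQ=p^2>n^2/4\geq3n$.

We claim that every term in the maximum in \eqref{max} is at most $Q$. This is clear if $|c_i|_v\leq Q$. Otherwise $|c_i|_v=Qp^a$ for an integer $a\geq1$. Since $d_{2n+1+i}\,c_i\in\Z$, we have
$$2n+1+i\ \geq\ Qp^a\ \geq\ 3n\cdot2^{a-1}\ \geq\ 3na.$$
So $i\geq a(n-1)\geq aD$. By \eqref{discrete} we get $|x|_v^{-i}\leq p^{-a}$, which proves the claim.

Finally, $Q\leq\eps_p\,p^{\kappa_p}|x|_v^D$, again by \eqref{discrete}.
\end{proof}

\begin{lemma}\label{finite}
For every prime $p$ and every place $v\mid p$,
$$|\lambda|_v\leq(\eps_p\,p^{\kappa_p})^2\,|y|_v^{D-n}.$$
\end{lemma}

\begin{proof}
If $|x|_v>1$, combine Lemma \ref{remainder} with \eqref{weight} and $|y|_v=|x|_v^2$.

Otherwise $|x|_v=|y|_v=1$, by Lemma \ref{height}. Then \eqref{denominator} and \eqref{weight} give $|\lambda|_v\leq p^{2\lfloor\log_pn\rfloor}$. This suffices if $p\leq n/2$ or $p>n$.

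Suppose then that $n/2<p\leq n$, so that $p$ is odd. We have $D\leq n/5<p-1$, and so Lemma \ref{middle}(2) excludes $|t|_v<1$. Hence $|t|_v=1$, and Lemma \ref{middle}(1) gives $|L_n'(x)|_v=1$. By \eqref{weight}, $|\lambda|_v=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Apply the product formula to $\lambda$, using \eqref{archimedean} and Lemmas \ref{finite} and \ref{height}:
$$1=\prod_v|\lambda|_v^{n_v}\leq\frac12\,(2\Lambda_n)^2\Big(\prod_{v\nmid\infty}|y|_v^{n_v}\Big)^{D-n}\leq2\Lambda_n^2\cdot5^{D-n}.$$
\end{proof}

\begin{remark}
For odd $n$, the zero $t=0$ of $P_n$ has degree $1$, and it is instructive to see how it escapes the argument. Its weight is $16^m\,m!^4/n!^2$, whose denominator is divisible by the square of every prime between $n/2$ and $n$. Lemma \ref{middle} prevents a nonzero zero of small degree from behaving in this way.
\end{remark}

\subsection{End of the proof}
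Suppose that $P_n^*$ is reducible. By Propositions \ref{small factor} and \ref{key}, we have $n\geq13$ and
\begin{equation}\label{final}
\log\Lambda_n\ \geq\ \tfrac12\big((n-D)\log5-\log2\big)
\end{equation}
for some $D$ satisfying \eqref{degree}.

If $n\geq121$, then $\sqrt n\leq n/11$, and the bounds \eqref{upper} of Rosser and Schoenfeld give
$$\log\Lambda_n=\theta(n/2)+\psi(n)-\theta(n)<0.50812\,n+1.4262\sqrt n<0.638\,n.$$
Since $D\leq n/5$, the right side of \eqref{final} exceeds $0.643\,n-0.35$. This is larger than $0.638\,n$, a contradiction.

If $13\leq n\leq120$, then \eqref{degree} and the list of primes up to $127$ show that $D\leq2$ for $n\leq22$, that $D\leq4$ for $n\leq88$, that $D\leq6$ for $n\leq112$, and that $D\leq12$ for $n\leq120$. The sequence $\Lambda_n$ is nondecreasing, so on a range of degrees it is bounded by its value at the end of the range. We obtain the following table.

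\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|c|c|c}
$n$ & $\Lambda_n$ is at most & $\log\Lambda_n<$ & $n-D\geq$ & right side of \eqref{final} $>$\\ \hline
13--15 & $\Lambda_{15}=2^3\cdot3^2\cdot5\cdot7$ & 7.9 & 11 & 8.5\\
16--21 & $\Lambda_{21}=2\,\Lambda_{15}$ & 8.6 & 14 & 10.9\\
22--25 & $\Lambda_{25}=5\cdot11\,\Lambda_{21}$ & 12.6 & 18 & 14.1\\
26--33 & $\Lambda_{33}=2\cdot3\cdot13\,\Lambda_{25}$ & 16.9 & 22 & 17.3\\
34--45 & $\Lambda_{45}=17\cdot19\,\Lambda_{33}$ & 22.7 & 30 & 23.7\\
46--61 & $\Lambda_{61}=7\cdot23\cdot29\,\Lambda_{45}$ & 31.2 & 42 & 33.4\\
62--85 & $\Lambda_{85}=2\cdot3\cdot31\cdot37\cdot41\,\Lambda_{61}$ & 43.7 & 58 & 46.3\\
86--120 & $\Lambda_{120}=43\cdot47\cdot53\cdot59\,\Lambda_{85}$ & 59.4 & 80 & 64.0
\end{tabular}
\end{center}

\noindent
Every row contradicts \eqref{final}. Hence $P_n^*$ is irreducible for all $n\geq2$, and Theorem \ref{main} is proved. \qed

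\bigskip
\section{Jacobi polynomials: the proof of Theorem \ref{Jacobi}}\label{Jacobi section}

We follow the argument of Section \ref{weights}, now without tracking constants. Let $\gamma=\alpha+\beta$, and let $n$ be large in terms of $\alpha$ and $\beta$. The polynomial $J_n(X)=P_n^{(\alpha,\beta)}(1+2X)$ is orthogonal on $[-1,0]$ to all polynomials of lower degree, for the weight $\rho(s)=(-s)^\alpha(1+s)^\beta$. By \cite[Chapter IV]{Szego},
\begin{align*}
J_n&=\sum_{k=0}^n\binom{n+\alpha}{n-k}\binom{n+\gamma+k}{k}X^k\\
&=[Z^n]\,\big(1+(1+X)Z\big)^{n+\alpha}(1+XZ)^{n+\beta},
\end{align*}
and
$$YJ_n''+\big(\alpha+1+(\gamma+2)X\big)J_n'=n(n+\gamma+1)J_n.$$

Let $p_0$ be the least prime greater than $n+\gamma$, so that $p_0=n+o(n)$. The coefficient of $X^k$ in $J_n$ has $p_0$-adic valuation $0$ for $k<p_0-n-\gamma$ and valuation $1$ otherwise. So $J_n$ has an irreducible factor of degree $n-o(n)$. It thus suffices to exclude, for large $n$, a zero $t=1+2x\neq0$ of degree $D=o(n)$. We keep the notation $y$, $K$, and $n_v$ of Section \ref{weights}, and set
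$$H:=\prod_{v\nmid\infty}\max(1,|x|_v)^{n_v}.$$
At the archimedean places we have $|y|_v\leq1/4$ and $|t|_v\leq1$. The product formula, applied to $y$ and to $t$, then gives
\begin{equation}\label{H}
H\geq2\qquad\text{and}\qquad\prod_{v\nmid\infty}\max(1,|t|_v^{-1})^{n_v}\leq\prod_{v\nmid\infty}\max(1,|t|_v)^{n_v}\leq H.
\end{equation}

Define
$$W(X):=\int_{-1}^0\frac{J_n(X)-J_n(s)}{X-s}\,\rho(s)\,ds,$$
so that $d_{n+\gamma}W\in\Z[X]$. Christoffel's formula \cite[(15.3.1)]{Szego} gives
\begin{equation}\label{Christoffel}
W(x)=-\frac{(n+\alpha)!\,(n+\beta)!}{n!\,(n+\gamma)!}\cdot\frac1{y\,J_n'(x)}\neq0.
\end{equation}
At the archimedean places, $|W(x)|_v\leq\max_{[-1,0]}|J_n'|\leq n^{O(1)}$, by \cite[(4.21.7) and (7.32.2)]{Szego}.

Put $\kappa_p'=0$ if $(n+\gamma)/2<p\leq n$, and $\kappa_p'=\lfloor\log_p(n+\gamma)\rfloor$ otherwise. We claim that for every place $v\mid p$,
\begin{equation}\label{Jacobi local}
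|W(x)|_v\leq\eps_p\,p^{\kappa_p'}\,\max(1,|x|_v)^{D-n-1}\,\max(1,|t|_v^{-1})^D.
\end{equation}

Suppose first that $|x|_v>1$. The proof of Lemma \ref{remainder} applies with $c_i=\int_{-1}^0s^{n+i}J_n(s)\rho(s)\,ds$ and $Q=\eps_p\,p^{\kappa_p'+1}$. We still have $pQ\geq3n$, and now $d_{2n+\gamma+1+i}\,c_i\in\Z$. So $|c_i|_v=Qp^a$ with $a\geq1$ implies $i\geq a(n-\gamma-1)\geq aD$, as that proof requires.

Suppose next that $|x|_v\leq1$. Then \eqref{Jacobi local} follows from $d_{n+\gamma}W\in\Z[X]$, unless $(n+\gamma)/2<p\leq n$. For such a prime, if $|t|_v<1$, then $|W(x)|_v\leq p\leq|t|_v^{-D}$ by \eqref{discrete}. If $|t|_v=1$, write $n=p+r$, so that $r+\gamma<p$. As in \eqref{Schur}, the second formula for $J_n$ gives $J_n\equiv T^pJ_r\pmod p$. The values $J_r(0)=\binom{r+\alpha}{r}$ and $J_r(-1)=\pm\binom{r+\beta}r$ are prime to $p$. Hence $|y|_v=1$, and $|J_n'(x)|_v=1$ by Lemma \ref{separable}. Each of the four factorials in \eqref{Christoffel} has $p$-adic valuation $1$, so $|W(x)|_v=1$. This proves \eqref{Jacobi local}.

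By the prime number theorem, $\sum_p\kappa_p'\log p=n/2+o(n)$. The product formula for $W(x)$, together with \eqref{H} and \eqref{Jacobi local}, now yields
$$2^{\,n+1-2D}\leq H^{\,n+1-2D}\leq e^{n/2+o(n)}.$$
Since $D=o(n)$ and $\log2>1/2$, this is impossible for large $n$. \qed

\bigskip
\begin{thebibliography}{MWK}

\bibitem[AR]{AR} K. Alladi and M. L. Robinson. Legendre polynomials and irrationality. {\em J. Reine Angew. Math.} {\bf 318} (1980), 137--155.

\bibitem[Be]{Beukers} F. Beukers. Legendre polynomials in irrationality proofs. {\em Bull. Austral. Math. Soc.} {\bf 22} (1980), 431--438.

\bibitem[BR]{BR} J. Bourgain and Z. Rudnick. On the nodal sets of toral eigenfunctions. {\em Invent. Math.} {\bf 185} (2011), 199--237.

\bibitem[CH]{CH} J. Cullinan and F. Hajir. On the Galois groups of Legendre polynomials. {\em Indag. Math.} {\bf 25} (2014), 534--552.

\bibitem[HS]{HS} {\em Correspondance d'Hermite et de Stieltjes}, Tome II. Gauthier-Villars, Paris, 1905.

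\bibitem[Ho]{Holt} J. B. Holt. The irreducibility of Legendre's polynomials. {\em Proc. London Math. Soc. (2)} {\bf 11} (1913), 351--356.

\bibitem[Il]{Ille} H. Ille. {\em Zur Irreduzibilit\"at der Kugelfunktionen}. Dissertation, Berlin, 1924.

\bibitem[MWK]{MWK} D. Mangoubi and A. Weller Kadets. On common roots of Legendre polynomials. Preprint, 2024.

\bibitem[Mo]{Molsen} K. Molsen. Zur Verallgemeinerung des Bertrandschen Postulates. {\em Deutsche Math.} {\bf 6} (1941), 248--256.

\bibitem[Na]{Nagura} J. Nagura. On the interval containing at least one prime number. {\em Proc. Japan Acad.} {\bf 28} (1952), 177--181.

\bibitem[RS]{RS} J. B. Rosser and L. Schoenfeld. Approximate formulas for some functions of prime numbers. {\em Illinois J. Math.} {\bf 6} (1962), 64--94.

\bibitem[Sc]{Schinzel} A. Schinzel. On the product of the conjugates outside the unit circle of an algebraic number. {\em Acta Arith.} {\bf 24} (1973), 385--399.

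\bibitem[Sz]{Szego} G. Szeg\H{o}. {\em Orthogonal Polynomials}, fourth edition. American Mathematical Society, Providence, 1975.

\bibitem[Wa]{Wahab} J. H. Wahab. New cases of irreducibility for Legendre polynomials. {\em Duke Math. J.} {\bf 19} (1952), 165--176.

\bibitem[Wi]{Wielandt} H. Wielandt. {\em Finite Permutation Groups}. Academic Press, New York, 1964.

\end{thebibliography}

\end{document}
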